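\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\frE}{\mathfrak{E}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfN}{\mathsf{N}}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\pot}{\mathbin{\widehat{\otimes}}}
\newcommand{\KK}{K\!K}
\DeclareMathOperator{\asmb}{asmb}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
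\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\title{The Bost Conjecture for colimits of coarsely embeddable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Bost Conjecture with coefficients for all countable groups which embed coarsely into Hilbert space, and for all subgroups of directed colimits of such groups. The coefficients may be any Banach algebra, and $l^1(G)$ may be replaced by any unconditional completion. This covers all exact groups, in particular linear groups, mapping class groups and $\operatorname{Out}(F_n)$. The Baum-Connes Conjecture follows for those of our groups which have the rapid decay property, for instance for mapping class groups. The main step is a transfer theorem which holds for every countable group.\\[2mm]
keywords: Bost Conjecture, Baum-Connes Conjecture, coarse embedding, transfer.\\[1mm]
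AMS-classification: 19K35, 46L80, 20F65.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Assembly maps}

Three \emph{assembly maps} for a countable group $G$ occur in this paper:
\begin{align}
\mu_{\cala}\colon\ & K_n^{\mathrm{top}}(G;A) \to K_n(\cala(G,A)); \label{ass_C}\\
\asmb\colon\ & K_n(\cala(G,\sfP_G\pot A)) \to K_n(\cala(G,A)); \label{ass_B}\\
\mu_r\colon\ & K_n^{\mathrm{top}}(G;\IC) \to K_n(C^*_r(G)). \label{ass_r}
\end{align}

Here $\cala(G)$ is an \emph{unconditional completion} in the sense of Lafforgue~\cite{La}. This means that it is the completion of $\IC G$ for a submultiplicative norm such that $\|\sum a_g g\|_{\cala}\le\|\sum b_g g\|_{\cala}$ whenever $|a_g|\le|b_g|$ for all $g$. The basic example is $l^1(G)$. For a Banach space $A$, let $\cala(G,A)$ be the completion of the space of finite sums $\sum a_g g$ with $a_g\in A$ for the norm $\bigl\|\sum\|a_g\|\,g\bigr\|_{\cala}$. If $A$ is a Banach algebra with an isometric $G$-action, this is a Banach algebra completion of $A\rtimes G$. For a subgroup $G'\subseteq G$ we define $\cala(G',A)$ using the restricted norm.

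In~\eqref{ass_C}, $A$ is a separable $G$-$C^*$-algebra and $\mu_{\cala}$ is the map of~\cite[Section~1.7]{La}. In~\eqref{ass_B}, $A$ is any $G$-Banach algebra and the map is induced by the Dirac morphism $\sfP_G\to\IC$ of Meyer and Nest~\cite{MN}; see Section~\ref{sec:functors}. The map~\eqref{ass_r} is the Baum-Connes assembly map.

\subsection{Conventions}

Groups are countable and discrete, and each carries a fixed proper length function $g\mapsto|g|$. Banach algebras are complex and need not have a unit. Groups act on them isometrically. We write $\pot$ for the projective tensor product and $\otimes$ for the minimal $C^*$-tensor product.

\subsection{Isomorphism Conjectures}

The \emph{Bost Conjecture with coefficients} asserts that~\eqref{ass_C} is bijective for $\cala(G)=l^1(G)$. The bijectivity of~\eqref{ass_B} is a version with Banach algebra coefficients. (A different version, which we do not consider, has a source defined by Banach $\KK$-theory~\cite{Pa3}.) The \emph{Baum-Connes Conjecture} asserts that~\eqref{ass_r} is bijective.

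\subsection{Colimits of coarsely embeddable groups}

Bartels, Echterhoff and L\"uck~\cite{BEL} proved the Bost Conjecture with $C^*$-coefficients for subgroups of directed colimits of hyperbolic groups. We replace hyperbolicity by coarse embeddability into Hilbert space. Let $\frE$ be the smallest class of groups with the following properties:
\begin{itemize}
\item every group which embeds coarsely into Hilbert space lies in $\frE$;
\item a group lies in $\frE$ if it is the colimit of a directed system of groups in $\frE$, with arbitrary structure maps;
\item if $q\colon G\to Q$ is a homomorphism, $Q\in\frE$, and $q^{-1}(L)\in\frE$ for all finite subgroups $L\subseteq Q$, then $G\in\frE$.
\end{itemize}
By the last property $\frE$ is closed under taking subgroups.

\begin{theorem}[Bost Conjecture]\label{the:main}
Let $G\in\frE$, let $\cala(G)$ be an unconditional completion, and let $n\in\IZ$. Then:
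\begin{enumerate}
\item The map~\eqref{ass_C} is bijective for every separable $G$-$C^*$-algebra $A$;
\item The map~\eqref{ass_B} is bijective for every $G$-Banach algebra $A$.
\end{enumerate}
\end{theorem}

Theorem~\ref{the:main} is the combination of Lemma~\ref{lem:vanishing}, Theorem~\ref{the:inheritance} and Theorem~\ref{the:embeddable}.

Every exact group embeds coarsely into Hilbert space~\cite{HR,Oz,Yu}. So the theorem applies to countable linear groups over arbitrary fields~\cite{GHW}, to mapping class groups of compact orientable surfaces~\cite{Ha,Ki}, to $\operatorname{Out}(F_n)$~\cite{BGH}, and to all groups of finite asymptotic dimension~\cite{HR}. The last class contains the hyperbolic groups.

\begin{corollary}[Baum-Connes Conjecture]\label{cor:BC}
If $G\in\frE$ has the rapid decay property, then~\eqref{ass_r} is bijective for all $n\in\IZ$. This applies to all subgroups of mapping class groups and, more generally, of hierarchically hyperbolic groups.
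\end{corollary}

\begin{proof}
Suppose that $G$ has the rapid decay property for a length function $\ell$. For large $s$, a multiple of the norm $\|(1+\ell)^sf\|_2$ defines an unconditional completion $\cala(G)\subseteq C^*_r(G)$, and this inclusion is an isomorphism on $K$-theory~\cite[Proposition~1.2]{La0}. Its composite with $\mu_{\cala}$ is $\mu_r$ by~\cite[Section~1.7]{La}. Now apply Theorem~\ref{the:main}.

Mapping class groups have the rapid decay property by~\cite{BM}. Hierarchically hyperbolic groups have it by~\cite{BHS2}, and they have finite asymptotic dimension by~\cite{BHS1}. The property passes to subgroups.
\end{proof}

In particular, if $G$ is a torsion-free subgroup of a mapping class group, then $0$ and $1$ are the only idempotents in $C^*_r(G)$.

\subsection{The transfer}

A \emph{compact convex $G$-space} is a non-empty compact convex subset of a Hausdorff locally convex space, together with an action of $G$ by affine homeomorphisms. Our new ingredient needs no assumption on the group.

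\begin{theorem}[Transfer]\label{the:transfer}
Let $G$ be any group, $\cala(G)$ an unconditional completion, $A$ a $G$-Banach algebra and $Z$ a compact convex $G$-space. Then the inclusion of the constant functions induces for all $n\in\IZ$ an injection
$$K_n(\cala(G,A))\to K_n(\cala(G,C(Z)\pot A)).$$
\end{theorem}

If $Z$ has a fixed point, one evaluates there. In general we use the de Rham complex of the simplex of finitely supported probability measures on $G$ in place of a fixed point. This simplex maps equivariantly to $Z$, so functions on $Z$ act on the complex. The complex has infinite length, and we cut it off by the closed forms of a large degree $k$. Functions do not preserve closed forms. However, for a suitable norm the cone operator in degree $k$ has norm $O(k^{-1/2})$, so that functions preserve closed forms up to an error of this size. This is enough for $K$-theory.

\subsection{Discussion of earlier work}

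Lafforgue~\cite{La} proved that~\eqref{ass_C} is bijective for a class which contains the groups with the Haagerup property (using~\cite{HK}), the discrete subgroups of reductive groups over local fields, and the groups acting properly and isometrically on weakly geodesic, strongly bolic, uniformly locally finite metric spaces. Hyperbolic groups are of the last kind~\cite{MY}. The result of~\cite{BEL}, which is formulated with a homotopy theoretic model of the assembly map, rests on this theorem. Paravicini~\cite{Pa2} treated subgroups and actions on trees. To our knowledge the Bost Conjecture was open for general linear groups, mapping class groups and $\operatorname{Out}(F_n)$, and the Baum-Connes Conjecture was open for mapping class groups.

For coarsely embeddable groups the \emph{injectivity} of the Baum-Connes map is due to Skandalis, Tu and Yu~\cite{STY}, following Yu~\cite{Yu} and Higson~\cite{Hi}. The passage to a compact convex space, to which a theorem of Tu~\cite{Tu} applies, is taken from~\cite{Hi,STY}. Theorem~\ref{the:transfer} turns their argument into a proof of surjectivity for unconditional completions. The use of representations of small exponential growth on weighted Banach spaces is Lafforgue's idea~\cite{La}. Transfers along contractible compact spaces are familiar from proofs of the Farrell-Jones Conjecture; see~\cite{BLR}. Our treatment of colimits adapts~\cite{BEL}.

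Alekseev and Finn-Sell~\cite{AFS} proved the Baum-Connes Conjecture for lacunary hyperbolic groups with the rapid decay property under a growth condition on injectivity radii. Corollary~\ref{cor:BC} removes this condition. On the other hand, the preprint~\cite{OA1} gives counterexamples to the surjectivity of~\eqref{ass_r}. As explained in~\cite{AFS}, they can be chosen of the form $V\rtimes Q$ with $V$ abelian and $Q$ a colimit of hyperbolic groups. Such groups lie in $\frE$, so rapid decay cannot simply be dropped from Corollary~\ref{cor:BC}.

\subsection{What remains open}

We do not prove the Bost Conjecture for all groups. (One of its consequences~\cite{BCM}, the $l^1$-Bass Conjecture, is obtained for all groups in the preprint~\cite{OA2}, which we do not use.) For an arbitrary group our method only reduces the conjecture to coefficients of the form $C(Z)\pot A$; see Corollary~\ref{cor:reduction}. We also do not know whether all groups covered by Lafforgue's theorem lie in $\frE$.

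Sections~\ref{sec:functors} to~\ref{sec:embeddable} deduce Theorem~\ref{the:main} from Theorem~\ref{the:transfer}. Sections~\ref{sec:transfer} and~\ref{sec:forms} prove Theorem~\ref{the:transfer} and use no $\KK$-theory.


\section{Homological functors and assembly maps}\label{sec:functors}

We use the standard properties of the $K$-theory of Banach algebras: homotopy invariance, the long exact sequence of an extension, and continuity for directed colimits with contractive structure maps. We also use \emph{Morita invariance}, which is due to Lafforgue (see~\cite{Pa1}), in the following form. If $p$ is an idempotent multiplier of a Banach algebra $C$ and $CpC$ spans a dense subspace of $C$, then the inclusion of the \emph{full corner} $pCp$ into $C$ is an isomorphism on $K$-theory.

For a group $Q$, let $\KK^Q$ be the triangulated Kasparov category of separable $Q$-$C^*$-algebras~\cite{MN}. Fix a homomorphism $q\colon G\to Q$, an unconditional completion $\cala(G)$ and a $G$-Banach algebra $A$. For a separable $Q$-$C^*$-algebra $D$ put
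\begin{equation}\label{def_H}
\calh_*(D)=K_*(\cala(G,D\pot A)),
\end{equation}
where $G$ acts diagonally, and on $D$ through $q$.

\begin{lemma}\label{lem:functor}
\begin{enumerate}
\item The functor $\calh_*$ factors through $\KK^Q$. There it is homological and compatible with countable direct sums;
\item For a subgroup $L\subseteq Q$, the group $\calh_*(c_0(Q/L))$ is a direct sum of groups $K_*(\cala(q^{-1}(L'),A))$ with $L'$ conjugate to $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A homotopy of $*$-homomorphisms induces a pointwise norm continuous path of contractive homomorphisms, so $\calh_*$ is homotopy invariant. An extension with a bounded linear section remains an extension after applying $\cala(G,-\pot A)$, since the section can be applied to each coefficient. Hence $\calh_*$ is split exact and has long exact sequences for mapping cones. The finite partial sums of a $c_0$-direct sum are ranges of contractive projections and have dense union. So compatibility with direct sums follows from continuity.

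Let $W_1\subseteq W_2$ be non-zero separable $Q$-Hilbert spaces. If $A$ is unital, then $D\otimes\calk(W_1)\to D\otimes\calk(W_2)$ induces the inclusion of a full corner, and hence an isomorphism on $\calh_*$. The same conclusion for general $A$ follows from the split extension $A\to A^+\to\IC$. Thus $\calh_*$ is stable. Every stable, split exact, homotopy invariant functor factors through $\KK^Q$; see~\cite{Th} and~\cite[Theorem~6.6]{Me}.

(ii) Decompose $Q/L$ into $G$-orbits. These have the form $G/G'$ with $G'=q^{-1}(L')$. If $A$ is unital, the characteristic function of the trivial coset exhibits $\cala(G',A)$ as a full corner in $\cala(G,c_0(G/G')\pot A)$. The general case follows as before.
\end{proof}

We recall some notions from~\cite[Sections~4 and~7]{MN}. An object of $\KK^Q$ is \emph{weakly contractible} if it is zero in $\KK^L$ for all finite subgroups $L\subseteq Q$. A morphism is a \emph{weak equivalence} if its cone is weakly contractible. Let $\CI$ be the localizing subcategory generated by the algebras induced from finite subgroups. It contains all proper $Q$-$C^*$-algebras and their retracts, and a weak equivalence between two of its objects is invertible. A \emph{Dirac morphism} is a weak equivalence $\sfP_Q\to\IC$ with $\sfP_Q\in\CI$. It exists and is unique up to isomorphism. We denote its cone by $\sfN_Q$.

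For $q=\id_G$, the map $\calh_n(\sfP_G)\to\calh_n(\IC)$ is by definition~\eqref{ass_B}. The next lemma is well known.

\begin{lemma}\label{lem:cellular}
The object $\sfP_Q$ lies in the localizing subcategory $\mathcal{T}_Q$ generated by the algebras $c_0(Q/L)$ with $L$ finite.
\end{lemma}

\begin{proof}
The functors $\KK^Q_*(c_0(Q/L),-)=K^L_*(-)$ take countable values and commute with countable direct sums. Hence Brown representability~\cite[Section~6]{MN} provides a morphism $P\to\IC$ with $P\in\mathcal{T}_Q$ whose cone $N$ satisfies $K^L_*(N)=0$ for all finite $L$. The restriction of $N$ to a finite subgroup $L$ lies in $\mathcal{T}_L$. It receives no non-zero morphism of any degree from the generators of $\mathcal{T}_L$, so it is zero. Thus $P\to\IC$ is a Dirac morphism.
\end{proof}

\begin{definition}[Fibered Bost Conjecture]
A group $Q$ satisfies the \emph{Fibered Bost Conjecture} if $\calh_*(\sfP_Q)\to\calh_*(\IC)$ is bijective, or equivalently $\calh_*(\sfN_Q)=0$, for all choices of $q\colon G\to Q$, $\cala(G)$ and $A$ in~\eqref{def_H}.
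\end{definition}

\begin{lemma}\label{lem:vanishing}
\begin{enumerate}
\item A group $Q$ satisfies the Fibered Bost Conjecture if and only if the following \emph{Vanishing Principle} holds for all $q\colon G\to Q$, $\cala(G)$ and $A$. If $K_*(\cala(q^{-1}(L),A))=0$ for every finite subgroup $L\subseteq Q$, then $K_*(\cala(G,A))=0$;
\item If $G$ satisfies the Fibered Bost Conjecture, then~\eqref{ass_C} and~\eqref{ass_B} are bijective for all $\cala(G)$, $A$ and $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemmas~\ref{lem:functor} and~\ref{lem:cellular}, the hypothesis of the Vanishing Principle implies $\calh_*(\sfP_Q)=0$. So the conjecture implies the principle. Conversely, apply the principle to the coefficients $\sfN_Q\pot A$. Its hypothesis holds by Lemma~\ref{lem:functor} for the homomorphism $q^{-1}(L)\to L$, because $\sfN_Q$ is zero in $\KK^L$.

(ii) For~\eqref{ass_B} take $q=\id$. Now let $A$ be a separable $G$-$C^*$-algebra. As functors of $A$, both sides of~\eqref{ass_C} are homological on $\KK^G$ and compatible with countable direct sums, and $\mu_{\cala}$ is natural. It is bijective for proper algebras~\cite[Section~1.7]{La}, hence on $\CI$, and in particular for $\sfP_G\otimes A$. The morphism $\sfP_G\otimes A\to A$ induces an isomorphism on $K_*^{\mathrm{top}}(G;-)$ by~\cite[Section~5]{MN}. Its cone $\sfN_G\otimes A$ is weakly contractible, so $K_*(\cala(G,\sfN_G\otimes A))=0$ by the Vanishing Principle. Hence it also induces an isomorphism on the target of~\eqref{ass_C}.
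\end{proof}


\section{The Fibered Bost Conjecture and colimits}

\begin{theorem}[Inheritance]\label{the:inheritance}
A group $Q$ satisfies the Fibered Bost Conjecture in each of the following cases:
\begin{enumerate}
\item There is a homomorphism $f\colon Q\to Q'$ such that the conjecture holds for $Q'$ and for $f^{-1}(L')$ for every finite subgroup $L'\subseteq Q'$;
\item We have $Q=\colim_{i\in I}Q_i$ for a directed system, with arbitrary structure maps, of groups for which the conjecture holds.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $q\colon G\to Q$, $\cala(G)$ and $A$.

(i) Suppose that the hypothesis of the Vanishing Principle holds for $q$. The principle for $f^{-1}(L')$ shows that $K_*(\cala((fq)^{-1}(L'),A))=0$ for every finite $L'\subseteq Q'$. The principle for $Q'$ then gives $K_*(\cala(G,A))=0$.

(ii) Form the pullbacks $G_i=G\times_QQ_i$, with projections $\psi_i\colon G_i\to G$ and $q_i\colon G_i\to Q_i$. Then $G=\colim_iG_i$. The formula
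$$\Bigl\|\sum_{g\in G_i}a_g\,g\Bigr\|_{\cala_i}=\Bigl\|\sum_{g\in G_i}|a_g|\,\psi_i(g)\Bigr\|_{\cala}$$
defines an unconditional completion $\cala_i(G_i)$. For a $G$-Banach algebra $C$ and $i\le j$, the maps $\cala_i(G_i,C)\to\cala_j(G_j,C)\to\cala(G,C)$ are contractive. Every finite sum over $G$ lifts to some $G_i$. If $x$ is a finite sum over $G_i$, then for large $j$ the map $\psi_j$ is injective on the support of the image of $x$ over $G_j$, so this image has the same norm as the image over $G$. Hence $\cala(G,C)=\colim_i\cala_i(G_i,C)$.

Take $C=\sfN_Q\pot A$. A finite subgroup $L\subseteq Q_i$ has finite image in $Q$, so $\sfN_Q$ is zero in $\KK^L$. Lemma~\ref{lem:functor} gives $K_*(\cala_i(q_i^{-1}(L),C))=0$, and the Vanishing Principle for $Q_i$ gives $K_*(\cala_i(G_i,C))=0$. By continuity $\calh_*(\sfN_Q)=K_*(\cala(G,C))=0$.
\end{proof}


\section{The Fibered Bost Conjecture and coarse embeddings}\label{sec:embeddable}

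In this section we assume Theorem~\ref{the:transfer}. Its first consequence holds for every group.

\begin{corollary}\label{cor:reduction}
Let $Z$ be a compact convex $G$-space. If~\eqref{ass_B} is bijective in all degrees for the coefficients $C(Z)\pot A$, then the same is true for the coefficients $A$.
\end{corollary}

\begin{proof}
The hypothesis says that $K_*(\cala(G,C(Z)\pot\sfN_G\pot A))=0$. Apply Theorem~\ref{the:transfer} to $\sfN_G\pot A$.
\end{proof}

A kernel $z\colon Q\times Q\to[0,\infty)$ is \emph{of negative type} if it is symmetric, vanishes on the diagonal, and satisfies $\sum\lambda_x\lambda_yz(x,y)\le0$ for all finitely supported real $(\lambda_x)$ with sum zero. We quote the following result from~\cite[Proposition~3.8 and Th\'eor\`eme~9.3]{Tu}; see also~\cite[Section~8]{MN}.

\begin{theorem}[Tu]\label{the:Tu}
Let $Z$ be a compact metrizable $Q$-space. Suppose that there is a continuous proper function $\psi\colon Z\times Q\to[0,\infty)$ such that $(x,y)\mapsto\psi(x^{-1}z,x^{-1}y)$ is of negative type for every $z\in Z$. Then the identity of $C(Z)$ factors in $Q$-equivariant $\KK$-theory through a proper algebra, and $C(Z)$ lies in $\CI$.
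\end{theorem}

\begin{theorem}\label{the:embeddable}
If $Q$ embeds coarsely into Hilbert space, then $Q$ satisfies the Fibered Bost Conjecture.
\end{theorem}

\begin{proof}
By assumption there are a map $f$ from $Q$ to a Hilbert space and functions $a_\pm\colon[0,\infty)\to[0,\infty)$ with $a_-(s)\to\infty$ for $s\to\infty$, such that the kernel $z(x,y)=\|f(x)-f(y)\|^2$ satisfies
$$a_-(|x^{-1}y|)\le z(x,y)\le a_+(|x^{-1}y|).$$
Let $Z$ be the set of all kernels of negative type which satisfy these inequalities, with the topology of pointwise convergence and the action $(gz)(x,y)=z(g^{-1}x,g^{-1}y)$. It is a metrizable compact convex $Q$-space. The function $\psi(z,g)=z(1,g)$ is continuous and proper, and $\psi(x^{-1}z,x^{-1}y)=z(x,y)$. So $C(Z)\in\CI$ by Theorem~\ref{the:Tu}.

A finite subgroup of $Q$ fixes a point of $Z$, and $Z$ contracts equivariantly to this point. Hence $\IC\to C(Z)$ is a weak equivalence. The composite $\sfP_Q\to\IC\to C(Z)$ is therefore a weak equivalence between objects of $\CI$, and so it is invertible. For any $q\colon G\to Q$, $\cala(G)$ and $A$, it follows that the composite
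$$\calh_*(\sfP_Q)\to\calh_*(\IC)\to\calh_*(C(Z))$$
is bijective. The second map is injective by Theorem~\ref{the:transfer}, applied to $Z$ as a $G$-space. Hence the first map is bijective.
\end{proof}


\section{From Fredholm complexes to the transfer}\label{sec:transfer}

\subsection{The required complexes}

Let $\Delta$ be the set of finitely supported probability measures on $G$, with the action by left translation. Let $V$ be the space of finitely supported real functions on $G$ with sum zero, equipped with the $l^1$-norm. For finite $F\subseteq G$, let $\Delta_F$ be the simplex of measures supported in $F$. A function $f\colon\Delta\to\IC$ is \emph{smooth} if its restriction to each $\Delta_F$ is smooth up to the boundary. Its derivative $df_\mu$ at $\mu\in\Delta$ is a linear map $V\to\IC$. Let $\calc$ be the algebra of smooth functions for which
$$\|f\|_{\calc}=\|f\|_\infty+\|df\|_\infty=\sup_\mu|f(\mu)|+\sup_\mu\|df_\mu\|$$
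is finite. This norm is submultiplicative and $G$-invariant.

An operator between Banach spaces is \emph{approximable} if it is a norm limit of bounded operators of finite rank. Finite direct sums carry the sum norm. The following result is proved in Section~\ref{sec:forms}.

\begin{theorem}[Construction of complexes]\label{the:complexes}
Let $t>0$, let $k\ge81$ be an integer and let $0<\delta\le k^{-1/2}$. Put $w(f,g)=e^{t|g|}\|f\|_{\calc}$ for $f\in\calc$ and $g\in G$. There are a complex of Banach spaces $E=(E^0\to\dots\to E^k)$ with differential $\partial$ and operators $\pi(f,g)$ of degree zero on $E$, linear in $f$, with the following properties:
\begin{enumerate}
\item\label{c:parametrix} We have $\|\partial\|\le1$, and there is an operator $b$ of degree $-1$ with $\|b\|\le4$ such that $1-\partial b-b\partial$ is approximable;
\item\label{c:unit} The operators $\pi(1,g)$ form a representation of $G$ by chain maps. There is a $G$-equivariant chain map $\IC\to E$, with $\IC$ in degree zero, which is a bounded chain homotopy equivalence after forgetting the action;
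\item\label{c:mult} We have $\|\pi(f,g)\|\le w(f,g)$ and
$$\|\pi(f,g)\pi(f',g')-\pi(f\cdot g(f'),gg')\|\le27k^{-1/2}\,w(f,g)\,w(f',g');$$
\item\label{c:comm} The commutator $[\partial,\pi(f,g)]$ has distance at most $3\delta\,w(f,g)$ from an approximable operator.
\end{enumerate}
\end{theorem}

The complex depends on $t$, $k$ and $\delta$, but the numerical constants do not. We will choose the three parameters in this order.

\subsection{Fredholm complexes}

Let $B$ be a unital Banach algebra. Operators between Banach right $B$-modules are bounded and $B$-linear. An operator has \emph{finite rank} if it factors through some $B^m$. It is \emph{compact} if it is a norm limit of such operators, and \emph{Fredholm} if it is invertible modulo compact operators. We write $\|T\|_{\mathrm{ess}}$ for the distance of $T$ from the compact operators.

We recall the index. By the Neumann series, a Fredholm operator $T\colon M\to M'$ is invertible modulo operators of finite rank. So there is $\phi\colon B^m\to M'$ such that $(T,\phi)\colon M\oplus B^m\to M'$ is split surjective. The identity of its kernel has finite rank, so the kernel is finitely generated projective. Put
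$$\ind(T)=[\ker(T,\phi)]-[B^m]\in K_0(B).$$
Adjoining a second map to $\phi$ adds a free summand to the kernel, so $\ind(T)$ does not depend on $\phi$. The index is locally constant, because operators close to a split surjection are split surjections with isomorphic kernels. In particular it depends only on the class of $T$ modulo compact operators.

A complex $M=(M^0\to\dots\to M^k)$ of Banach $B$-modules with differential $\partial$ is \emph{Fredholm} if it has a \emph{parametrix}, that is, an operator $b$ of degree $-1$ such that $1-\partial b-b\partial$ is compact. Modulo compact operators we then have $(\partial+b)^2=1+b^2$. Since $b$ is nilpotent,
\begin{equation}\label{inverse}
(\partial+b)^{-1}=(\partial+b)\sum_{i=0}^k(-b^2)^i
\end{equation}
modulo compact operators. Define $\chi(M,\partial)=\ind(\partial+b\colon M^{\mathrm{even}}\to M^{\mathrm{odd}})$. This does not depend on $b$, because the parametrices form a convex set.

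\begin{lemma}\label{lem:euler}
\begin{enumerate}
\item If $M$ is boundedly chain homotopy equivalent to a finitely generated projective module $M_0$ in degree zero, then $\chi(M,\partial)=[M_0]$;
\item For all $k$ and $C$ there is $\varepsilon>0$ with the following property. Let $(M,\partial)$ be a complex of length $k$ with a parametrix $b$ such that $\|\partial\|,\|b\|\le C$. If $\partial'$ is another differential on $M$ with $\|\partial'-\partial\|_{\mathrm{ess}}\le\varepsilon$, then $(M,\partial')$ is Fredholm and $\chi(M,\partial')=\chi(M,\partial)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The complex $M$ is the direct sum of $M_0$ and a contractible complex. Let $b$ be zero on the first summand and a contraction on the second. Then $\partial+b$ is zero on the first summand and invertible on the second.

(ii) We compute in the Banach algebra of operators on $M$ modulo compact operators. The element $\Theta=\partial'b+b\partial'$ has degree zero, commutes with $\partial'$, and has distance at most $2C\varepsilon$ from $1$. For small $\varepsilon$ it is invertible, and a lift $b'$ of $b\Theta^{-1}$ of degree $-1$ is a parametrix for $\partial'$. Moreover $(\partial'+b')-(\partial+b)$ has norm $O(\varepsilon)$, with a constant depending only on $C$. By~\eqref{inverse}, the norm of $(\partial+b)^{-1}$ is bounded in terms of $k$ and $C$. So for small $\varepsilon$ the segment from $\partial+b$ to $\partial'+b'$ consists of Fredholm operators.
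\end{proof}

\subsection{Proof of Theorem~\ref{the:transfer}}

The extension $C_0(0,1)\to C_0(0,1]\to\IC$ yields a natural isomorphism $K_1(\cala(G,A))\cong K_0(\cala(G,C_0(0,1)\pot A))$. The map $K_0(\cala(G,A))\to K_0(\cala(G,A^+))$ is split injective. So it suffices to treat $K_0$ for unital $A$. Put $B=\cala(G,A)$, and let $x\in K_0(B)$ map to zero in $K_0(\cala(G,C(Z)\pot A))$. We show that $x=0$.

\smallskip
\emph{Step 1: the choice of $t$.}
For $0<t\le1$ let $\cala_t(G)$ be the unconditional completion with norm $\|\sum e^{t|g|}a_g\,g\|_{\cala}$. Put
$$B_t=\cala_t(G,A),\qquad C_t=\cala_t(G,\calc\pot A),$$
where normed spaces are completed when we form $\pot$.

Choose $z_0\in Z$ and define an equivariant affine map $\beta\colon\Delta\to Z$ by $\beta(\mu)=\sum_y\mu(y)\,yz_0$. Let $\mathcal{P}\subseteq C(Z)$ be the algebra generated by the continuous affine functions. It is $G$-invariant, and it is dense by the Stone-Weierstrass Theorem. A continuous affine function on $Z$ is bounded, so its composite with $\beta$ has bounded derivative. Hence $\beta^*$ maps $\mathcal{P}$ into $\calc$. Let $\mathcal{P}_t$ be $\mathcal{P}$ with the invariant submultiplicative norm $\|f\|_\infty+t\|d\beta^*f\|_\infty$, and put $R_t=\cala_t(G,\mathcal{P}_t\pot A)$. Then $\beta^*$ induces a bounded homomorphism $R_t\to C_t$ which is the identity on $B_t$.

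As $t\to0$, the norm of a fixed element of $\mathcal{P}$ decreases to its supremum norm. The projective norm of an algebraic tensor is an infimum over finite decompositions, and these may be taken in dense subspaces. Hence the norm in $R_t$ of a finite sum of terms $(f\otimes a)g$ decreases to its norm in $\cala(G,C(Z)\pot A)$. This shows
$$\colim_{t\to0}B_t=B,\qquad\colim_{t\to0}R_t=\cala(G,C(Z)\pot A).$$
By continuity there is $t$ such that $x$ lifts to an element of $K_0(B_t)$ which vanishes in $K_0(R_t)$, and hence in $K_0(C_t)$. Fix this $t$. After stabilizing, we find idempotents $p_0,p_1\in M_m(B_t)$ and elements $u,v\in M_m(C_t)$ with
$$x=[p_0]-[p_1],\qquad u=p_1up_0,\qquad v=p_0vp_1,\qquad vu=p_0,\qquad uv=p_1.$$
We norm a matrix by the sum of the norms of its entries. Let $\lambda\ge1$ bound the norms of $p_0$, $p_1$, $u$ and $v$.

\smallskip
\emph{Step 2: coupling with the complex.}
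For $k$ and $\delta$ still to be chosen, let $E$ be as in Theorem~\ref{the:complexes}. Then $\bfE=\cala(G,E\pot A)$ is a Banach right $B$-module by $(\xi\otimes a)g\cdot a'g'=(\xi\otimes a\,g(a'))gg'$. Let $\mathcal{L}(E)$ be the algebra of bounded operators on $E$, with the \emph{trivial} $G$-action. The algebra $\cala(G,\mathcal{L}(E)\pot A)$ acts contractively on $\bfE$ by the $B$-linear operators
$$(T\otimes a)g\cdot(\xi\otimes a')g'=(T\xi\otimes a\,g(a'))gg'.$$
In particular $\partial$ and $b$ act coefficientwise on $\bfE$, with norms at most $1$ and $4$. If $T$ has rank one, then $(T\otimes a)g$ factors through $B$. So $(T\otimes a)g$ is compact whenever $T$ is approximable.

Put $\Pi((f\otimes a)g)=(\pi(f,g)\otimes a)g$. Apply the estimates~\ref{c:mult} and~\ref{c:comm} of Theorem~\ref{the:complexes} to each elementary tensor, and use that $\|\cdot\|_{\cala}$ is monotone and submultiplicative. It follows that $\Pi$ extends to a linear map from $C_t$ to the operators of degree zero on $\bfE$, and that for $y,y'\in C_t$
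\begin{gather}
\|\Pi(y)\|\le\|y\|,\qquad\|\Pi(y)\Pi(y')-\Pi(yy')\|\le27k^{-1/2}\|y\|\,\|y'\|,\label{Pi_mult}\\
\|[\partial,\Pi(y)]\|_{\mathrm{ess}}\le3\delta\,\|y\|.\label{Pi_comm}
\end{gather}
The same inequalities hold for matrices acting on $\bfE^m$.

By Theorem~\ref{the:complexes}~\ref{c:unit}, the restriction of $\Pi$ to $B_t$ is a homomorphism into the chain maps. So $P_i=\Pi(p_i)$ is an idempotent chain map, and $M_i=P_i\bfE^m$ is a Fredholm complex with parametrix $P_ibP_i$ of norm at most $4\lambda$.

The map $\IC\to E$ induces a chain homotopy equivalence $B^m\to\bfE^m$, which intertwines $p_i$ and $P_i$ because $\IC\to E$ is equivariant. Compressing a homotopy inverse and a homotopy by these idempotents, we see that $p_iB^m\to M_i$ is a chain homotopy equivalence. Lemma~\ref{lem:euler}~(i) gives
\begin{equation}\label{chi_p}
\chi(M_i,\partial)=[p_i]\in K_0(B)\qquad(i=0,1).
\end{equation}

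\smallskip
\emph{Step 3: the choice of $k$.}
Put $U=P_1\Pi(u)P_0\colon M_0\to M_1$ and $U'=P_0\Pi(v)P_1\colon M_1\to M_0$. Both have degree zero and norm at most $\lambda^3$. The operator $U'U$ is a product of five values of $\Pi$, and $p_0vp_1up_0=p_0$. Four applications of~\eqref{Pi_mult} give the first of the inequalities
$$\|U'U-P_0\|\le108\,\lambda^5k^{-1/2},\qquad\|UU'-P_1\|\le108\,\lambda^5k^{-1/2},$$
and the second is symmetric. Fix $k$ so large that the right hand side is at most $1/2$. Then, for every $\delta\le k^{-1/2}$, the operator $U$ is invertible and $\|U^{-1}\|\le2\lambda^3$.

\smallskip
\emph{Step 4: the choice of $\delta$.}
Consider the differential $\partial'=U^{-1}\partial U$ on $M_0$. By~\eqref{Pi_comm},
$$\|\partial'-\partial\|_{\mathrm{ess}}=\|U^{-1}P_1[\partial,\Pi(u)]P_0\|_{\mathrm{ess}}\le6\lambda^6\delta.$$
Choose $\delta$ so small that this is at most the number $\varepsilon$ which Lemma~\ref{lem:euler}~(ii) provides for $k$ and $C=4\lambda$. Then
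$$\chi(M_0,\partial)=\chi(M_0,\partial')=\chi(M_1,\partial),$$
since $U$ is an isomorphism of complexes $(M_0,\partial')\to(M_1,\partial)$. By~\eqref{chi_p} we obtain $x=0$. \qed


\section{Some complexes of differential forms}\label{sec:forms}

It remains to prove Theorem~\ref{the:complexes}. Fix $t$, $k$ and $\delta$ as in its statement.

\subsection{A norm on alternating forms}

For an alternating $j$-linear map $\omega\colon V^j\to\IC$ define $|\omega|\in[0,\infty]$ by
$$|\omega|^2=\sup\Bigl\{\sum_{i_1<\dots<i_j}|\omega(v_{i_1},\dots,v_{i_j})|^2\ \Big|\ n\ge1,\ v_1,\dots,v_n\in V,\ \sum_{i=1}^n\|v_i\|^2\le1\Bigr\}.$$
This is the absolute value for $j=0$ and the operator norm for $j=1$. We use the conventions $\iota_v\omega=\omega(v,\dots)$ and, for a $1$-form $\phi$,
$$(\phi\wedge\omega)(v_0,\dots,v_j)=\sum_i(-1)^i\phi(v_i)\,\omega(v_0,\dots,\widehat{v_i},\dots,v_j).$$

\begin{lemma}\label{lem:norm}
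Let $\omega$ have degree $j$. For a $1$-form $\phi$, a vector $v\in V$ and a bounded linear map $T\colon V\to V$ we have
$$|\phi\wedge\omega|\le|\phi|\,|\omega|,\qquad|\iota_v\omega|\le2\sqrt{j}\,\|v\|\,|\omega|,\qquad|T^*\omega|\le\|T\|^j|\omega|.$$
\end{lemma}

\begin{proof}
Fix $v_1,\dots,v_n$ with $\sum\|v_i\|^2\le1$, and let $J\colon\mathbb{R}^n\to V$ send the standard basis to these vectors. The sum in the definition of $|\omega|^2$ is $\|J^*\omega\|_2^2$, for the standard Hilbert norm on the exterior algebra of $\IC^n$. On that Hilbert space, exterior multiplication by $J^*\phi$ has norm $\|J^*\phi\|_2\le|\phi|$. This gives the first inequality.

The second is clear for $j\le1$. Let $j\ge2$ and $\|v\|=1$. Test $\omega$ on the family consisting of $j^{-1/2}v$ and the vectors $(1-1/j)^{1/2}v_i$, and keep only the terms which involve the first vector. This gives
$$|\omega|^2\ge\frac1j\Bigl(1-\frac1j\Bigr)^{j-1}\|J^*\iota_v\omega\|_2^2\ge\frac1{4j}\|J^*\iota_v\omega\|_2^2.$$
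The third inequality is immediate from the definition.
\end{proof}

For the usual supremum norm on forms, the product of the constants in the first two inequalities is of order $j$. Here it is of order $\sqrt j$, and this gain is responsible for Theorem~\ref{the:complexes}~\ref{c:mult}.

\subsection{Homotopy operators}

Let $\Omega^j$ be the space of families of smooth complex $j$-forms on the simplices $\Delta_F$ which are compatible with restriction to faces. An element $\alpha\in\Omega^j$ gives at each $\mu\in\Delta$ an alternating form $\alpha_\mu$ on $V$. Put
$$\rho(\mu)=\sum_y\mu(y)\,|y|,\qquad\|\alpha\|=\sup_{\mu\in\Delta}e^{-t\rho(\mu)}|\alpha_\mu|,\qquad\|\alpha\|_\delta=\|\alpha\|+\delta\|d\alpha\|.$$
Since $|\rho(g\mu)-\rho(\mu)|\le|g|$, Lemma~\ref{lem:norm} gives for $g\in G$ and $f\in\calc$
\begin{equation}\label{basic}
\|g\alpha\|\le e^{t|g|}\|\alpha\|,\qquad\|f\alpha\|\le\|f\|_\infty\|\alpha\|,\qquad\|df\wedge\alpha\|\le\|df\|_\infty\|\alpha\|.
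\end{equation}

Let $o\in\Delta$ be the point mass at $1\in G$. Let $\ev$ be the chain map which sends a function $f$ to the constant function $f(o)$ and is zero in positive degrees.

\begin{lemma}\label{lem:homotopies}
There are operators $c$ and $H$ of degree $-1$ and a chain map $S$ on $\Omega^*$ such that:
\begin{enumerate}
\item $dc+cd=1-\ev$, and $\|c\alpha\|\le4j^{-1/2}\|\alpha\|$ for $\alpha\in\Omega^j$ with $j\ge1$;
\item $dH+Hd=1-S$ and $\|S\alpha\|\le2\|\alpha\|$, and $\|H\alpha\|\le\delta\|\alpha\|$ for $\alpha\in\Omega^j$ with $j\le k+1$;
\item In each degree, $S$ is an approximable operator from the space of forms with finite norm $\|\cdot\|$ to the space of forms with finite norm $\|\cdot\|_\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi_0,\Phi_1\colon\Delta\to\Delta$ be affine maps. Put $\Phi_s=(1-s)\Phi_0+s\Phi_1$, and let $\Phi_s'\colon V\to V$ be its linear part, which has norm at most $1$. The usual homotopy operator
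$$(I\alpha)_\mu=\int_0^1(\Phi'_s)^*\bigl(\iota_{\Phi_1\mu-\Phi_0\mu}\,\alpha_{\Phi_s\mu}\bigr)\,ds$$
satisfies $dI+Id=\Phi_1^*-\Phi_0^*$. This can be checked on each $\Delta_F$, whose images lie in a finite simplex. For $\alpha\in\Omega^j$, Lemma~\ref{lem:norm} gives
\begin{equation}\label{homotopy}
e^{-t\rho(\mu)}|(I\alpha)_\mu|\le2\sqrt j\,\|\Phi_1\mu-\Phi_0\mu\|\,\|\alpha\|\int_0^1\|\Phi_s'\|^{j-1}e^{t(\rho(\Phi_s\mu)-\rho(\mu))}\,ds.
\end{equation}

(i) Let $c$ be the operator $I$ for the constant map $\Phi_0=o$ and $\Phi_1=\id$. Then $\|\Phi'_s\|\le s$, $\rho(\Phi_s\mu)\le\rho(\mu)$ and $\|\mu-o\|\le2$. So the right hand side of~\eqref{homotopy} is at most $4j^{-1/2}\|\alpha\|$.

(ii) Let $R>0$ and $F=\{y\in G\mid|y|\le R\}$. Let $r\colon\Delta\to\Delta_F$ be the affine map which moves all mass outside $F$ to $1\in G$. Let $H_1$ be the operator $I$ for $\Phi_0=r$ and $\Phi_1=\id$. With $a=\mu(G\setminus F)$ we have $\|\mu-r\mu\|=2a$ and $\rho(\Phi_s\mu)\le\rho(\mu)-(1-s)Ra$. Since
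$$a\int_0^1e^{-t(1-s)Ra}\,ds\le\frac1{tR},$$
we obtain $\|H_1\alpha\|\le4\sqrt j\,(tR)^{-1}\|\alpha\|$ from~\eqref{homotopy}. Fix $R$ with $4\sqrt{k+1}\,(tR)^{-1}\le\delta/2$.

Next fix $0<\eta<1$ with $e^{t\eta R}\le2$ and $8\eta\sqrt{k+1}\le\delta/2$. For $\theta\in\Delta_F$ put $r_\theta=(1-\eta)r+\eta\theta$, and let $H_\theta$ be the operator $I$ for $\Phi_0=r_\theta$ and $\Phi_1=r$. Here $\|r\mu-r_\theta\mu\|\le2\eta$ and $\rho(\Phi_s\mu)\le\rho(\mu)+\eta R$. Hence $\|r_\theta^*\alpha\|\le2\|\alpha\|$ and $\|H_\theta\alpha\|\le8\eta\sqrt j\,\|\alpha\|$. Choose a smooth probability density $\kappa$ on the affine hull of $\Delta_F$ with support in the interior of $\Delta_F$. The operators
$$S=\int r_\theta^*\,\kappa(\theta)\,d\theta,\qquad H=H_1+\int H_\theta\,\kappa(\theta)\,d\theta$$
have the required properties.

(iii) We have $S\alpha=r^*\sigma(\alpha)$, where $\sigma(\alpha)$ is the form on $\Delta_F$ given by
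$$\sigma(\alpha)_\nu=(1-\eta)^j\,\eta^{-\dim\Delta_F}\int_{\Delta_F}\kappa\Bigl(\frac{\nu'-(1-\eta)\nu}{\eta}\Bigr)\,(\alpha|_{\Delta_F})_{\nu'}\,d\nu'.$$
The kernel is smooth in $(\nu,\nu')$, so it is a $C^1$-limit of polynomials on $\Delta_F\times\Delta_F$. A polynomial kernel gives an operator of finite rank. The supremum norm of $\alpha|_{\Delta_F}$ is bounded by a multiple of $\|\alpha\|$, and $\|r^*\omega\|_\delta$ is bounded by a multiple of the $C^1$-norm of $\omega$. The claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{the:complexes}}

For $j<k$ let $E^j$ be the completion of $\{\alpha\in\Omega^j\mid\|\alpha\|_\delta<\infty\}$ for the norm $\|\cdot\|_\delta$. Define $E^k$ in the same way from the \emph{closed} $k$-forms, on which $\|\cdot\|_\delta=\|\cdot\|$. All operators below are defined on smooth forms and extended by continuity.

\smallskip
\ref{c:parametrix} Put $\partial=\delta d$ and $b=\delta^{-1}H$. Clearly $\|\partial\|\le1$. Since $dH=1-S-Hd$, every form $\alpha$ of degree at most $k$ satisfies
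\begin{equation}\label{dH}
\|dH\alpha\|\le3\|\alpha\|+\delta\|d\alpha\|\le3\|\alpha\|_\delta.
\end{equation}
Hence $\|b\alpha\|_\delta=\delta^{-1}\|H\alpha\|+\|dH\alpha\|\le4\|\alpha\|_\delta$. We have $1-\partial b-b\partial=S$, which is approximable on $E^j$ for $j<k$ by Lemma~\ref{lem:homotopies}~(iii).

In positive degrees $dc=1-cd$. So $dc$ is bounded from the $k$-forms with norm $\|\cdot\|_\delta$ to $E^k$. Therefore $dcS$ is approximable from the $k$-forms with norm $\|\cdot\|$ to $E^k$. On closed $k$-forms $S=dcS$, so $S$ is also approximable on $E^k$.

\smallskip
\ref{c:mult} Put $h=H+cS$. In positive degrees $dh+hd=(1-S)+S=1$. On $(k+1)$-forms, the norm of $h$ with respect to $\|\cdot\|$ is at most
$$\delta+8(k+1)^{-1/2}\le\gamma,\qquad\text{where }\gamma=9k^{-1/2}\le1.$$
Write $m(f,g)\alpha=f\cdot g\alpha$. For $j<k$ let $\pi(f,g)=m(f,g)$ on $E^j$. These operators are exactly multiplicative, and they have norm at most $w(f,g)$ by~\eqref{basic}. For a closed $k$-form $\alpha$ define the closed form
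$$\pi(f,g)\alpha=dh(f\cdot g\alpha)=m(f,g)\alpha-\epsilon(f,g)\alpha,\qquad\epsilon(f,g)\alpha=h(df\wedge g\alpha).$$
By~\eqref{basic}, with respect to $\|\cdot\|$ we have
$$\|m(f,g)\|\le e^{t|g|}\|f\|_\infty,\qquad\|\epsilon(f,g)\|\le\gamma\,e^{t|g|}\|df\|_\infty.$$
So $\|\pi(f,g)\|\le w(f,g)$ on $E^k$ as well. Put $(f'',g'')=(f\cdot g(f'),gg')$. On closed $k$-forms,
$$\pi(f,g)\pi(f',g')-\pi(f'',g'')=\epsilon(f'',g'')-\epsilon(f,g)\pi(f',g')-m(f,g)\epsilon(f',g').$$
Each of the three terms has norm at most $\gamma\,w(f,g)\,w(f',g')$, and $3\gamma=27k^{-1/2}$.

\smallskip
\ref{c:unit} Since $\epsilon(1,g)=0$, the operator $\pi(1,g)$ is translation by $g$ in every degree. The inclusion of the constant functions is an equivariant chain map $\IC\to E$. By Lemma~\ref{lem:homotopies}~(i), evaluation at $o$ is a homotopy inverse, with the bounded homotopy $\delta^{-1}c$.

\smallskip
\ref{c:comm} The commutator vanishes on $E^k$. Let $\alpha$ have degree $j<k$ and put $\omega=df\wedge g\alpha$. Then $d\omega=-df\wedge g\,d\alpha$, so $\|\omega\|_\delta\le w(f,g)\|\alpha\|_\delta$ by~\eqref{basic}. If $j<k-1$, then $[\partial,\pi(f,g)]\alpha=\delta\omega$, and the estimate follows.

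Let $j=k-1$. The operator $dh$ fixes the closed $k$-form $d(f\cdot g\alpha)$. Hence
$$[\partial,\pi(f,g)]\alpha=\delta\,dh\bigl(d(f\cdot g\alpha)-f\cdot g\,d\alpha\bigr)=\delta\,dh\omega=\delta\,dH\omega+\delta\,dcS\omega.$$
By~\eqref{dH}, the first summand defines an operator $E^{k-1}\to E^k$ of norm at most $3\delta\,w(f,g)$. The second defines an approximable operator, by what we showed about $dcS$ in the proof of~\ref{c:parametrix}. \qed


\end{document}
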